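\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage{euscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\A{\EuScript{A}}
\def\B{\EuScript{B}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Id{\mathrm{Id}}
\def\Jac{\mathrm{Jac}}
\def\e{\epsilon}
\def\la{\lambda}

\begin{document}

\title[Measurable rigidity without fiber bunching]
{Measurable rigidity without fiber bunching for smooth cocycles over partially hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth $GL(m,\R)$-valued cocycles over an accessible center bunched partially hyperbolic diffeomorphism that preserves a volume with nonzero Lyapunov exponents. Such diffeomorphisms form a $C^1$-open and dense subset of the center bunched volume-preserving ones. We prove that a measurable conjugacy between an arbitrary cocycle and a uniformly quasiconformal one, for example the identity, is $C^\infty$. We also prove that a cocycle which is bounded in measure is isometric for a $C^\infty$ family of inner products. We assume neither fiber bunching nor existence of holonomies, and no higher order bunching in the base.
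\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Liv\v{s}ic \cite{Liv} proved that a measurable solution of the cohomological equation with real-valued H\"older data over a hyperbolic system is continuous. Statements of this kind turn the output of ergodic theory into geometric information, and they are a basic tool in rigidity theory. For non-commutative groups they were first obtained under conditions which limit the growth of the cocycle in terms of the hyperbolicity in the base, see for example \cite{PW}. Such conditions are known as {\em fiber bunching}. For linear cocycles over hyperbolic systems, Butler \cite{Bu} was able to remove them using periodic orbits; see also \cite{DeW}. Over accessible partially hyperbolic systems, the real-valued theory was developed in \cite{KK,ASV,W}. Linear cocycles were studied by Kalinin and Sadovskaya \cite{KS13,KS16,KS23}, and diffeomorphism cocycles by Sadovskaya \cite{S}.

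To our knowledge, all results on measurable conjugacies between non-commutative cocycles over partially hyperbolic systems assume existence of holonomies, or fiber bunching of the cocycle or of its blocks. There is a reason for this. A cocycle that is measurably conjugate to a bounded one has holonomies along almost every stable and unstable leaf. However, the paths given by accessibility may lie in the exceptional leaves, and there is no closing or shadowing property to take their place. A second restriction appears in the study of smoothness. Already for real-valued cocycles, Wilkinson's theorem \cite{W} gives a $C^r$ solution only if the base is strongly $r$-bunched, and this fails for large $r$ whenever there is a nonzero center exponent.

In this paper we remove both restrictions for smooth linear cocycles, provided that the volume has nonzero Lyapunov exponents. We make no attempt to construct holonomies along an exceptional leaf. Instead, we show that the property of having a Taylor expansion on a set of density one passes along {\em every} stable and unstable leaf, even for an unbounded solution. Pesin theory gives one point with this property, and accessibility then gives all points.

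\subsection{Basic definitions}
Throughout, smooth means $C^\infty$, and $X$ is a compact connected manifold of dimension $d$. We call a diffeomorphism $f$ of $X$ {\em partially hyperbolic} if there are a $Df$-invariant splitting $TX=E^s\oplus E^c\oplus E^u$ with nontrivial $E^s$ and $E^u$, a Riemannian metric, and positive continuous functions $\la<1$, $\hat\la<1$, $\xi<\hat\xi^{-1}$ such that
\begin{equation}\label{ph}
\|Df\,v^s\|<\la<\xi<\|Df\,v^c\|<\hat\xi^{-1}<\hat\la^{-1}<\|Df\,v^u\|
\end{equation}
pointwise, for all unit vectors $v^*\in E^*$. It is {\em center bunched} if one can arrange that $\la<\xi\hat\xi$ and $\hat\la<\xi\hat\xi$. It is {\em accessible} if any two points are joined by a path made of finitely many arcs in leaves of the stable and unstable foliations $W^s$ and $W^u$. A {\em volume} is a probability measure with a positive continuous density. Our assumptions on the base are the following.

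\begin{itemize}
\item[{\bf (A)}] $f$ is a smooth accessible center bunched partially hyperbolic diffeomorphism preserving a volume $\mu$.
\item[{\bf (B)}] All Lyapunov exponents of $f$ with respect to $\mu$ are nonzero.
\end{itemize}

Under (A), the measure $\mu$ is ergodic \cite{BW}. By \cite{DW}, \cite[Theorem A$'$]{ACW} and \cite{Av}, conditions (A) and (B) hold on a $C^1$-open and dense subset of the smooth center bunched partially hyperbolic diffeomorphisms preserving a given smooth volume. There is no restriction on the dimension of $E^c$ or on the signs of the center exponents, and $E^c$ need not be integrable.

\begin{definition}
A {\em smooth cocycle} $\A$ over $f$ is given by a smooth map $x\mapsto\A_x$ from $X$ to $GL(m,\R)$. Its iterates are $\A^0_x=\Id$ and, for $n\in\N$,
$$
\A^n_x=\A_{f^{n-1}x}\cdots\A_x \quad\text{and}\quad \A^{-n}_x=(\A^n_{f^{-n}x})^{-1}.
$$
The cocycle is {\em uniformly quasiconformal} if $\|\A^n_x\|\,\|(\A^n_x)^{-1}\|$ is bounded in $x$ and $n$. It is {\em bounded in measure} if
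$$
\sup_{n\in\N}\;\mu\,\{x:\ \|\A^n_x\|+\|(\A^n_x)^{-1}\|>R\}\to0\quad\text{as }R\to\infty.
$$
\end{definition}

\subsection{Smooth cocycles that are bounded in measure are isometric}

\begin{theorem}\label{isometric}
Let $f$ satisfy {\em (A)} and {\em (B)}, and let $\A$ be a smooth cocycle over $f$.
\begin{itemize}
\item[{\bf (a)}] Every measurable $\A$-invariant family of inner products, or of conformal structures, on $\R^m$ coincides almost everywhere with a smooth one.
\item[{\bf (b)}] If $\A$ is bounded in measure, then there is a smooth family of inner products $\{\tau_x\}$ such that $\A_x:(\R^m,\tau_x)\to(\R^m,\tau_{fx})$ is an isometry for every $x\in X$.
\end{itemize}
\end{theorem}

Continuity in (a) was known for fiber bunched H\"older cocycles over partially hyperbolic systems \cite[Theorem 3.1]{KS13}, and for all H\"older cocycles over hyperbolic systems \cite{Bu}. Part (b) can be compared with \cite[Theorem 1.2]{S}, where the values of a diffeomorphism cocycle are assumed to be uniformly bounded.

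\subsection{Smoothness of a measurable conjugacy between two cocycles}
A {\em measurable conjugacy} between $\A$ and $\B$ is a measurable map $\Phi:X\to GL(m,\R)$ such that $\A_x=\Phi_{fx}\,\B_x\,\Phi_x^{-1}$ for $\mu$-almost every $x$. Our main result is the following.

\begin{theorem}\label{conjugacy}
Let $f$ satisfy {\em (A)} and {\em (B)}. Let $\A$ and $\B$ be smooth cocycles over $f$, with $\B$ uniformly quasiconformal. Then every measurable conjugacy between $\A$ and $\B$ coincides almost everywhere with a smooth conjugacy.
\end{theorem}

For $\B\equiv\Id$ this is a measurable Liv\v{s}ic theorem for arbitrary smooth matrix cocycles. Even continuity of $\Phi$ is new, already for $SL(2,\R)$. The closest results are \cite[Theorem 4.2]{KS16} and \cite[Theorem 1.6]{S}, which give continuity for cocycles with holonomies. Some assumption on $\B$ is needed, as shown by the example in \cite[Section 9]{PW}. Taking $m=1$, $\A=e^\varphi$ and $\B\equiv1$, we obtain the $C^\infty$ conclusion of \cite[Theorem A]{W} with (B) in place of strong bunching of all orders.

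\begin{corollary}
If $f$ satisfies {\em (A)} and {\em (B)} and $\varphi:X\to\R$ is smooth, then every measurable solution of $\,u\circ f-u=\varphi$ coincides almost everywhere with a smooth one.
\end{corollary}

The next corollary applies to a class of diffeomorphism cocycles which are not assumed to have holonomies, and so are not covered by \cite{S}.

\begin{corollary}\label{projective}
Let $f$ satisfy {\em (A)} and {\em (B)}, and let $\A$ be a smooth $SL(m,\R)$-valued cocycle, acting by diffeomorphisms of $\mathcal M=\R P^{m-1}$. Suppose that $\A$ is measurably conjugate in $\mathrm{Homeo}(\mathcal M)$ to a cocycle whose iterates lie in a compact subset of $\mathrm{Homeo}(\mathcal M)$. Then $\A$ is isometric for a smooth family of Riemannian metrics on $\mathcal M$.
\end{corollary}

\subsection{Smoothness of measurable invariant sections}
All the statements above are deduced from one theorem.

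\begin{theorem}\label{sections}
Let $f$ satisfy {\em (A)} and {\em (B)}, and let $\A$ be a smooth cocycle over $f$ that preserves a measurable family of norms on $\R^m$. Then every measurable $\sigma:X\to\R^m$ satisfying $\sigma(fx)=\A_x\,\sigma(x)$ almost everywhere coincides almost everywhere with a smooth function.
\end{theorem}

Assumption (B) enters only in Proposition \ref{one point}. We do not know whether it can be dropped. Smoothness of the cocycle and linearity of its action are both essential in our proof, so we do not settle the corresponding questions for H\"older cocycles or for general diffeomorphism cocycles.

Several ingredients come from earlier work. The boxes in Section \ref{boxes} are a version of the juliennes of \cite{GPS,BW}, and the comparison of boxes with balls follows the idea of \cite{BW}. Holonomies on a set of full measure were used in \cite{V,Bu}. Proposition \ref{one point} is a pointwise form of Journ\'e's lemma \cite{J}, close to de la Llave's theorem on Whitney regularity on Pesin sets \cite{dlL}. Pointwise jets were also used in \cite{W}. The main step of our proof is Proposition \ref{propagation}.

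Section \ref{estimates} sets up coordinates and gives two estimates for smooth functions. In Section \ref{boxes} we study the boxes and derive a large deviation bound, which is used in Section \ref{holonomies} to control the holonomies. Theorem \ref{sections} is proved in Section \ref{main proof}, and the remaining results in Section \ref{other proofs}.

\section{Local coordinates and estimates}\label{estimates}

We assume (A) from now on. Constants denoted by $c,C>0$ do not depend on the order of a derivative, while $C_j$ may depend on the order $j$. Their values may change from line to line.

\subsection{Charts and plaques}
We take the functions in \eqref{ph} smooth, and fix an upper bound $\vartheta<1$ for $\la$, $\la/\xi$, $\la/(\xi\hat\xi)$ and their counterparts for $f^{-1}$. We write $x_k=f^kx$ and
$\la_k=\la_k(x)=\la(x_0)\cdots\la(x_{k-1})$, and we define $\xi_k$ and $\hat\xi_k$ in the same way.

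Let $d_s,d_c,d_u$ be the dimensions of $E^s,E^c,E^u$. For $v=(v^s,v^c,v^u)\in\R^{d_s}\times\R^{d_c}\times\R^{d_u}$, let $|v|$ be the maximum of the Euclidean norms of the components. We use $v^{cs}$ and $v^{cu}$ for the corresponding pairs of components. At each $x$ we fix a chart centered at $x$, of uniform size and with uniform bounds on all derivatives. We require that it identify $E^s_x,E^c_x,E^u_x$ isometrically with the three factors, and that the first factor lie in $W^s(x)$. We identify points near $x$ with their coordinates and write $B(x,r)=\{|v|\le r\}$. When the orbit of $x$ is fixed, $z_k=f^kz$ is read in the chart at $x_k$. The map $f$ from this chart to the next one is denoted by $F_k$. Its derivative at $0$ is block diagonal.

We fix a small $r_1>0$. A {\em stable plaque at $x$} is a piece of a stable leaf that passes through a point $(0,w)$ with $|w|\le r_1$ and is a graph over $\{|v^s|\le r_1\}$. We parametrize it by $v^s$. Unstable plaques are defined likewise. The plaques are uniformly smooth. Let $W^s_{loc}(z)$ be the ball of radius $10r_1$ in $W^s(z)$. We will use the standard estimates
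\begin{align}
\|D^j(f^k|_{W^s_{loc}(z)})\|&\le C_j\vartheta^k &&(j\ge1,\ k\ge0),\label{leaf}\\
\|f^{\pm n}\|_{C^j}+\|\A^{\pm n}\|_{C^j}&\le C_j\,e^{Cn(j+1)} &&(j,n\ge0).\label{crude}
\end{align}
Both foliations are absolutely continuous, see \cite{BW}. Thus the conditional measures of $\mu$ on plaques, and the transverse measures, have densities bounded above and below with respect to the Riemannian ones.

Finally, we fix $r_2>0$ much smaller than $r_1$. A {\em short leg} is an arc of length at most $r_2$ in a stable or unstable leaf. By \cite[Lemma 4.5]{W}, any two points of $X$ are joined by a uniformly bounded number of short legs.

\subsection{Estimates for smooth functions}
The first estimate is the usual interpolation inequality. If a function $g$ on a fixed ball has bounded derivatives of all orders and oscillation at most $\delta\le1$, then
\begin{equation}\label{interpolation}
\|D^jg\|\le C_{j,\eta}\,\delta^{1-\eta}\quad\text{for all }j\ge1\text{ and }\eta>0.
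\end{equation}
The second one says that a function which varies slowly on a ball, and is very small on a set that is not too small, is small on the whole ball.

\begin{lemma}\label{remez}
For any $k,K\in\N$ and $c,\Gamma>0$ there is $K'$ with the following property. Let $u$ be a smooth function on a ball $B\subset\R^k$ of radius $\delta\le1$ such that
$$
\|D^ju\|\le C_j\,r^{-\Gamma}(r^c/\delta)^j\quad\text{for all }j\ge0,
$$
and suppose that $|u|\le r^{K'}$ on a subset of measure at least $r^\Gamma$. Then $\|u\|_{C^K(B)}\le r^K$, provided that $r$ is below a threshold depending only on $k,K,c,\Gamma$ and $(C_j)$.
\end{lemma}

We emphasize that $K'$ does not depend on the constants $C_j$.

\begin{proof}
Since $\delta$ is bounded below by a power of $r$, we may rescale, increase $K$, and assume that $\delta=1$. We choose $p>K$ with $cp>\Gamma+K+1$. The derivatives of order $p$ are $O(r^{K+1})$. By Taylor's formula, it suffices to find one point where all derivatives of order less than $p$ are $O(r^{K+1})$.

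Let $h=r^{2\Gamma+1}$. There is a cube of side $h$ in $B$ in which the given set has density at least a constant times $r^\Gamma$. Let $u_l$ be the Taylor polynomial of $u$ of degree $l\ge p$ at its center. On the cube, $|u-u_l|\le C_l\,r^{-\Gamma}h^{l+1}$. By the Remez inequality \cite{BG}, the supremum of a polynomial of degree $l$ on a cube is at most $(4k/\alpha)^l$ times its supremum on any subset of density $\alpha$. Hence, on the cube,
$$
|u_l|\le C_l\,r^{-\Gamma l}\,(r^{K'}+r^{-\Gamma}h^{l+1})\le C_l\,(r^{K'-\Gamma l}+r^{l+1}).
$$
The derivatives of $u$ at the center of order less than $p$ are at most $C_lh^{-p}$ times this bound. We choose first $l$ and then $K'$ large.
\end{proof}

\section{Dynamical boxes and large deviations}\label{boxes}

\subsection{Geometry of the boxes}
Let $0<a<1/4$. For $x\in X$ and small $\rho>0$, let $N=N(x,\rho)$ be the least integer such that $\la_N\le\rho^{1+a}\xi_N$, and let $w_k=\rho/\hat\xi_k$. Then $c|\log\rho|\le N\le C|\log\rho|$, with constants independent of $a$. For $k\le N$,
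$$
w_k=\rho\cdot\frac{\la_k}{\xi_k\hat\xi_k}\cdot\frac{\xi_k}{\la_k}
\le\rho\cdot\vartheta^k\cdot C\vartheta^{N-k}\rho^{-1-a}=C\vartheta^N\rho^{-a}.
$$
So we can fix $a$ such that, for all small $\rho$,
\begin{equation}\label{weights}
\rho^C\le w_k\le\rho^{2a}\ \text{ for }0\le k\le N,\quad\text{and}\quad \la_N\le\rho^aw_N.
\end{equation}
The last inequality holds since $\xi<\hat\xi^{-1}$. For $t\ge1$ we define the {\em box}
$$
J(x,\rho,t)=\{z:\ |z_k|\le t\,w_k\ \text{ for }0\le k\le N\}.
$$
We also set $v(x,\rho)=w_N^{d_u}/\Jac(Df^N|_{E^u_x})$ and $V(x,\rho)=\rho^{d-d_u}v(x,\rho)$. Note that $V(x,\rho)\ge\rho^C$.

The first lemma is stated for general $N$, since we will also apply it to the final part of an orbit segment.

\begin{lemma}\label{stable}
For each $t\ge1$ there is $t'$ such that the following holds. Let $x\in X$, $\rho>0$, $N\ge0$ and $w_k=\rho/\hat\xi_k$ satisfy $\la_N\le\rho\,\xi_N$, and let $|z_k|\le tw_k\le r_1/2$ for $0\le k\le N$. If $z'$ lies on the stable plaque of $z$ and $y=((z')^s,0,0)$, then
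$$
|z'_k-y_k|\le t'w_k\quad\text{for }0\le k\le N.
$$
\end{lemma}

\begin{proof}
Since $r_1$ is small and the inequalities \eqref{ph} are strict, both $|y_k|$ and $|z'_k-z_k|$ are at most $Cr_1\la_k$. The vectors $\Delta_k=z'_k-z_k-y_k$ satisfy $\Delta_{k+1}=M_k\Delta_k+e_k$, where
$$
M_k=\int_0^1DF_k(z_k+y_k+\theta\Delta_k)\,d\theta,\qquad e_k=F_k(z_k+y_k)-F_k(z_k)-F_k(y_k).
$$
Here $\|M_k-DF_k(0)\|\le Cr_1$. As $F_k(0)=0$, center bunching gives
$$
|e_k|\le C|z_k||y_k|\le Ct\rho\,\la_k/\hat\xi_k\le Ct\rho\,\xi_k.
$$
We put $\hat\Delta_k=\Delta_k/(\rho\xi_k)$ and $\Delta=\max_k|\hat\Delta_k|$. The block diagonal map $DF_k(0)/\xi(x_k)$ uniformly contracts the $s$-component and uniformly expands the $cu$-component. So there is $\theta_0<1$ such that, for $0\le k<N$,
$$
|\hat\Delta^s_{k+1}|\le\theta_0\Delta+Ct\quad\text{and}\quad|\hat\Delta^{cu}_k|\le\theta_0\Delta+Ct.
$$
Also, $|\hat\Delta^s_0|=|z^s|/\rho\le t$ and $|\hat\Delta_N|\le C\la_N/(\rho\xi_N)\le C$. It follows that $\Delta\le Ct$. Thus $|z'_k-y_k|\le|z_k|+Ct\rho\xi_k\le t'w_k$.
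\end{proof}

\begin{lemma}\label{unstable}
Fix $t\ge1$ and let $\rho\to0$. Let $W$ be the unstable plaque at $x$ through a point $(b,0)$, where $b\in\R^{d_s+d_c}$ and $|b|\le t\rho/2$. Then $z^{cs}=b+o(\rho)$ on $W\cap J(x,\rho,t)$. The map $q(z)=z_N^u/w_N$ sends this set diffeomorphically onto $\{|q|\le t\}$, with Jacobian $(1+o(1))/v(x,\rho)$ in the coordinate $z^u$.
\end{lemma}

\begin{proof}
The first claim holds since $E^u$ is continuous. We show by induction that
$$
W_k=f^k\{z\in W:\ |z_i|\le tw_i\text{ for }0\le i\le k\}
$$
is the part of an unstable plaque at $x_k$ that lies over $\{|v^u|\le tw_k\}$. This is true for $k=0$. By \eqref{weights}, on $W_k$ we have $F_k=DF_k(0)+o(w_k)$ and $DF_k=DF_k(0)+O(\rho^a)$. The map $\hat\xi(x_k)DF_k(0)$ uniformly contracts the $cs$-component and uniformly expands the $u$-component. Hence $F_k(W_k)$ lies in $\{|v^{cs}|\le tw_{k+1}\}$, and it is a graph over a set containing $\{|v^u|\le tw_{k+1}\}$. This completes the induction. In the $u$-coordinates, the Jacobian of this step is $(1+O(\rho^a))\,\Jac(Df|_{E^u_{x_k}})$. Since $N\rho^a\to0$, the formula for the Jacobian of $q$ follows.
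\end{proof}

The next lemma gives smooth coordinates on a box enlarged by a power of $\rho$.

\begin{lemma}\label{chart}
Let $\rho$ be small, $0\le n<N$, and $\omega_k=\rho^{-a}w_k$. For every $(\alpha,\alpha')$ in the unit ball of $\R^{d_s+d_c}\times\R^{d_u}$, there is a unique point $z=\omega_n\Psi(\alpha,\alpha')$ in the chart at $x_n$ such that
$$
z^{cs}=\omega_n\alpha,\quad (f^{N-n}z)^u=\omega_N\alpha',\quad\text{and}\quad|f^{k-n}z|\le\omega_k\ \text{ for }n\le k\le N.
$$
Moreover, $\|\Psi\|_{C^j}\le C_j$ uniformly in $x$, $\rho$ and $n$.
\end{lemma}

\begin{proof}
On the unit ball, $F_k(\omega_kv)/\omega_{k+1}=L_kv+R_k(v)$. Here $L_k$ is block diagonal, and the norms of $L_k^{cs}$ and $(L_k^u)^{-1}$ are uniformly less than one. Since $\omega_k\le\rho^a$, the maps $R_k$ tend to $0$ in every $C^j$ norm as $\rho\to0$. The required orbits, rescaled by $\omega_k$, are the solutions $(v_n,\dots,v_N)$ of
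$$
v^{cs}_n=\alpha,\quad v^{cs}_{k+1}=L^{cs}_kv^{cs}_k+R^{cs}_k(v_k),\quad
v^u_N=\alpha',\quad v^u_k=(L^u_k)^{-1}(v^u_{k+1}-R^u_k(v_k)).
$$
The right sides define a uniform contraction of the unit ball for the norm $\max_k|v_k|$. Its derivatives of each order are bounded independently of $N$. So the fixed point is unique, and it depends on $(\alpha,\alpha')$ with uniform bounds on all derivatives.
\end{proof}

\subsection{Measures of the boxes}
We call a measure {\em leafwise uniform} if its conditional measures on stable and on unstable plaques have densities uniformly bounded above and below. The volume $\mu$ has this property.

\begin{lemma}\label{compare}
Let $\nu$ be leafwise uniform. For each $t\ge1$ there are $t'$ and $C$ such that the following hold for all $x$ and all small $\rho$.
\begin{itemize}
\item[{\bf (a)}] If $Z$ is a measurable union of unstable plaques at $x$, then
$$
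\frac{\nu(Z\cap B(x,t\rho))}{\rho^d}\le C\,\frac{\nu(Z\cap J(x,\rho,t'))}{V(x,\rho)},\qquad
\frac{\nu(Z\cap J(x,\rho,t))}{V(x,\rho)}\le C\,\frac{\nu(Z\cap B(x,t'\rho))}{\rho^d}.
$$
\item[{\bf (b)}] Let $y$ be joined to $x$ by a short stable leg. Then every stable plaque at $x$ that meets $J(y,\rho,t)$ also meets $J(x,\rho,t')$. If $Z$ is a measurable union of stable plaques at $x$, then
$$
\frac{\nu(Z\cap J(y,\rho,t))}{V(y,\rho)}\le C\,\frac{\nu(Z\cap J(x,\rho,t'))}{V(x,\rho)}.
$$
\item[{\bf (c)}] Let $\zeta$ be in the unit ball of $\R^{d_c+d_u}$ and $\eta>0$. The set of $z\in J(x,\rho,4)$ with $|(z^c/\rho,\,q(z))-\zeta|<\eta$ has $\mu$-measure at least $c(\eta)V(x,\rho)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider an unstable plaque that meets $B(x,t\rho)$. For large $t'$, it meets $B(x,t'\rho)$ in a set of leaf volume comparable to $\rho^{d_u}$. By Lemma \ref{unstable}, it meets $J(x,\rho,t')$ in a set of leaf volume comparable to $v(x,\rho)$. Since $J(x,\rho,t)\subset B(x,t\rho)$, both inequalities follow by disintegrating $\nu$.

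(b) The functions $\la,\xi,\hat\xi$ and $\Jac(Df|_{E^u})$ are H\"older, so their products along the forward orbits of $x$ and $y$ have bounded ratios. Hence $N(x,\rho)-N(y,\rho)$ is bounded, and the quantities $w_k$ and $V$ for $x$ and $y$ are comparable. Lemma \ref{stable}, with base point $y$, shows that a plaque meeting $J(y,\rho,t)$ contains a point of $J(x,\rho,t')$. As $\la<\hat\xi^{-1}$, the leaf ball of radius $\rho$ around this point lies in $J(x,\rho,t'+C)$. The plaque meets $J(y,\rho,t)$ in leaf volume at most $C\rho^{d_s}$, and we again disintegrate $\nu$.

(c) We apply Lemma \ref{unstable} to the plaques with $|b^s|\le\rho$ and $|b^c/\rho-\zeta^c|<\eta/2$, assuming $\eta<1$, and use absolute continuity of $W^u$.
\end{proof}

\subsection{Large deviations}
Let $\mathcal G^u$ be the set of Gibbs $u$-states, that is, invariant probability measures with absolutely continuous conditional measures on unstable leaves. Let $\mathcal G^s$ be the corresponding set for $f^{-1}$. We use two known facts. First, $\mathcal G^u$ is compact and convex, and the conditional densities of its elements on plaques are uniformly bounded above and below \cite{PS}, \cite[Section 11.2]{BDV}. Second, for every continuous $\varphi$ and $\e>0$ there are $c,C>0$ such that
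\begin{equation}\label{gibbs}
\mu\Big\{x:\ \frac1n\sum_{k<n}\varphi(x_k)>\max_{\nu\in\mathcal G^u}\int\varphi\,d\nu+\e\Big\}\le Ce^{-cn}\quad\text{for all }n,
\end{equation}
see \cite{Do,CYZ}.

\begin{proposition}\label{deviations}
For every continuous $\varphi:X\to\R$ and $\e>0$ there are $c,C>0$ such that
$\mu\{x:\ |\frac1n\sum_{k<n}\varphi(x_k)-\int\varphi\,d\mu|>\e\}\le Ce^{-cn}$ for all $n$.
\end{proposition}

\begin{proof}
Let $\nu\in\mathcal G^u\cap\mathcal G^s$. It is leafwise uniform. Parts (a) and (b) of Lemma \ref{compare}, with $Z$ the union of all plaques, give $\nu(B(y,\rho))\le C\nu(B(x,C\rho))$ whenever $x$ and $y$ are joined by a short stable leg. Using $f^{-1}$ we get the same for unstable legs, and then for all $x$ and $y$ by accessibility. Integration in $x$ with respect to $\mu$ yields $\nu(B(y,\rho))\le C\rho^d$. So $\nu\ll\mu$, and $\nu=\mu$ by ergodicity.

Since $\mathcal G^u$ is compact and convex, each of its neighborhoods contains one defined by finitely many inequalities $\int\varphi_i\,d\nu'<\max_{\mathcal G^u}\int\varphi_i\,d\nu+\e'$. By \eqref{gibbs}, the empirical measure $\frac1n\sum_{k<n}\delta_{x_k}$ lies in a given neighborhood of $\mathcal G^u$ except for a set of $x$ of exponentially small measure. It is also the empirical measure of $x_{n-1}$ under $f^{-1}$, and $\mu$ is invariant, so the same holds for $\mathcal G^s$. By compactness, the intersection of small enough neighborhoods of $\mathcal G^u$ and $\mathcal G^s$ lies in any given neighborhood of $\mu$.
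\end{proof}

\section{Existence and properties of the holonomies}\label{holonomies}

In this section and the next, $\A$ and $\sigma$ are as in Theorem \ref{sections}. Let
$$
\kappa_n(x)=\log\big(\|\A^n_x\|\,\|(\A^n_x)^{-1}\|\big).
$$
Since $\A$ preserves a measurable norm, recurrence and the subadditive ergodic theorem show that $\kappa_{\pm n}/n\to0$ almost everywhere and in $L^1$.

By Lusin's theorem there is a compact set $X_0$ with $\mu(X_0)>1/2$ on which $\sigma$ and the invariant norm are continuous. We fix an invariant set $Y$ of full measure on which the invariance equations hold, $\kappa_{\pm n}=o(n)$, and the forward and backward orbits visit $X_0$ with frequency $\mu(X_0)$.

\begin{lemma}\label{hol}
Let $x\in Y$, and let $W\ni x$ be a smooth disk such that $\|D^j(f^n|_W)\|\le C_je^{-\gamma n}$ for some $\gamma>0$ and all $j\ge1$, $n\ge0$. Let $n_0$ be such that $\kappa_n(x)\le\gamma n/2$ for all $n\ge n_0$. Then the limit $H_{x,y}=\lim_{n\to\infty}(\A^n_y)^{-1}\A^n_x$ exists for $y\in W$, and
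\begin{itemize}
\item[{\bf (H1)}] $\|H_{x,\,\cdot}\|_{C^j(W)}\le C'_j\,e^{Cn_0}$, where $C$ depends only on $\A$, and $C_j'$ only on $\A$, $\gamma$ and the constants $C_i$;
\item[{\bf (H2)}] $\sigma(y)=H_{x,y}\,\sigma(x)$ for all $y\in W\cap Y$.
\end{itemize}
\end{lemma}

\begin{proof}
We use a submultiplicative norm $\|\cdot\|_j$ equivalent to the $C^j(W)$ norm, namely $\sum_{i\le j}\sup\|D^i\cdot\|/i!$. The functions $H_n(y)=(\A^n_y)^{-1}\A^n_x$ satisfy
$$
H_{n+1}=H_n(\Id+R_n),\quad\text{where }\ R_n(y)=(\A^n_x)^{-1}(\A_{y_n}^{-1}\A_{x_n}-\Id)\,\A^n_x.
$$
For $n\ge n_0$ we have $\|R_n\|_j\le C_je^{-\gamma n/2}$. For all $n$, the function $y\mapsto\A_{y_n}^{-1}$ has norm at most $e^C(1+C_je^{-\gamma n})$, and hence $\|H_{n_0}\|_j\le C_je^{Cn_0}$. This gives convergence and (H1).

The proof of (H2) follows that of \cite[Proposition 5.1]{S}. Since $\kappa_n(x)=o(n)$,
$$
\A^n_yH_{x,y}(\A^n_x)^{-1}=\A^n_x\prod_{k\ge n}(\Id+R_k(y))\,(\A^n_x)^{-1}\to\Id.
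$$
The orbits of $x$ and $y$ are in $X_0$ simultaneously at infinitely many times. Along these times,
$$
\A^n_y\big(\sigma(y)-H_{x,y}\sigma(x)\big)=\sigma(y_n)-\A^n_yH_{x,y}(\A^n_x)^{-1}\sigma(x_n)\to0.
$$
On $X_0$ the invariant norm is comparable to the Euclidean one, so $\sigma(y)=H_{x,y}\sigma(x)$.
\end{proof}

By \eqref{leaf}, the lemma applies to compact disks in stable leaves. For $x\in Y$ and $y\in W^s(x)$ we set $\sigma^s(y)=H_{x,y}\sigma(x)$. By (H2), this does not depend on the choice of $x$. Thus $\sigma^s$ is defined on all stable leaves that meet $Y$, satisfies $\sigma^s(fy)=\A_y\sigma^s(y)$, and agrees with $\sigma$ on $Y$. Using $f^{-1}$, we define $\sigma^u$ in the same way.

\begin{proposition}\label{tails}
There are $c,C>0$ and a measurable function $T:Y\to[1,\infty)$ such that $\mu\{T>R\}\le CR^{-c}$ for all $R\ge1$, and
$$
\|\sigma^*\|_{C^j(W^*_{loc}(z))}\le C_j\,T(z)\,|\sigma(z)|\quad\text{for all }z\in Y,\ j\ge0,\ *\in\{s,u\}.
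$$
\end{proposition}

\begin{proof}
Let $\gamma=-\log\vartheta$, and choose $l$ with $\int\kappa_l\,d\mu<\gamma l/4$. Subadditivity gives $\kappa_n(x)\le\frac1l\sum_{k<n}\kappa_l(x_k)+C$. By Proposition \ref{deviations}, $\mu\{\kappa_n>\gamma n/2\}\le Ce^{-cn}$. The same bound holds for $\kappa_{-n}=\kappa_n\circ f^{-n}$. So the least $n_0(z)$ such that $\kappa_{\pm n}(z)\le\gamma n/2$ for all $n\ge n_0(z)$ has an exponential tail. By (H1) we can take $T=e^{Cn_0}$.
\end{proof}

It is important that $T$ enters this estimate to the first power for every $j$. This is a feature of linear cocycles.

\section{Proof of Theorem \ref{sections}}\label{main proof}

\subsection{Regular points}
Let $(Z_r)$ be a family of measurable sets indexed by small $r>0$. We call it {\em thin at $x$} if $\mu(Z_r\cap B(x,tr))=o(r^d)$ for every $t$. We call it {\em box-thin at $x$} if $\mu(Z_r\cap J(x,r,t))=o(V(x,r))$ for every $t$. By Lemma \ref{compare}(a), the two notions agree for unions of unstable plaques.

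We fix $\Gamma$ so large that both $r^\Gamma$ and $\mu\{T>r^{-\Gamma}\}$ are $o(r^d)$ and $o(V(x,r))$, uniformly in $x$.

\begin{definition}
A point $x$ is {\em regular} if there is a smooth function $P_x:B(x,r_1)\to\R^m$ such that the family $\{|\sigma-P_x|>r^K\}$ is thin at $x$ for every $K$. A set of points is {\em uniformly regular} if, in addition, the functions $P_x$ are bounded in each $C^j$ norm and the $o(r^d)$ estimates are uniform in $x$ for each $K$ and $t$.
\end{definition}

We say that a family of smooth functions $Q_r:B(x,r^{1/4})\to\R^m$ is {\em admissible at $x$} if $\|Q_r\|_{C^j}\le C_j\,r^{-(j+1)/4}$ for all $j$. In the next two lemmas, the conclusions are uniform in $x$ whenever the assumptions are.

\begin{lemma}\label{criterion}
Suppose that for every $K$ there is an admissible family $Q^K_r$ at $x$ such that $\{|\sigma-Q^K_r|>r^K\}$ is thin at $x$. Then $x$ is regular.
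\end{lemma}

\begin{proof}
Let $K'\ge K$ and $r/2\le r'\le r$, with $r$ small. Then $|Q^K_r-Q^{K'}_{r'}|\le2r^K$ on at least half of $B(x,r/2)$. By Lemma \ref{remez}, for each $j$ there is $K(j)\ge j$ such that
$$
\|Q^K_r-Q^{K'}_{r'}\|_{C^j(B(x,r))}\le r^j\quad\text{whenever }K\ge K(j).
$$
Summing over dyadic scales, we see that the $j$-jet of $Q^K_r$ at $x$ converges as $r\to0$, with error $O(r^j)$. The limit does not depend on $K\ge K(j)$. These limits define a formal power series, which by Borel's lemma is the Taylor series of a smooth function $P_x$. For $K\ge K(j)$, Taylor's formula and admissibility give
$$
|Q^K_r-P_x|=O(r^j+r^{j+1}r^{-(j+2)/4})=O(r^{j/2})\quad\text{on }B(x,tr).
$$
As $j$ is arbitrary, $x$ is regular. In the uniform case the coefficients of each order are bounded, so the same cutoffs can be used in Borel's lemma for all $x$.
\end{proof}

\begin{lemma}\label{spread}
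For every $K$ there is $K'$ such that the following holds. Let $Q_r$ be admissible at $x$, and let $\{|\sigma-Q_r|>r^{K'}\}$ be thin (respectively, box-thin) at $x$. Then for $*\in\{s,u\}$ there is a thin (respectively, box-thin) family $Z^*_r$ of unions of $*$-plaques at $x$ such that
$$
|\sigma^*-Q_r|\le r^K\quad\text{on }B(x,r^{1/2})\setminus Z^*_r.
$$
In particular, $\{|\sigma-Q_r|>r^K\}$ is both thin and box-thin at $x$.
\end{lemma}

\begin{proof}
Let $G_r$ be the set of $z\in Y\cap B(x,r^{1/2})$ with $|\sigma(z)-Q_r(z)|\le r^{K'}$ and $T(z)\le r^{-\Gamma}$. Its complement is thin (box-thin). Let $Z^*_r$ be the union of the $*$-plaques that meet $G_r$ in leaf volume less than $r^\Gamma$. Then $\mu(Z^*_r\cap G_r)\le Cr^\Gamma$, and so $Z^*_r$ is thin (box-thin).

On any other plaque, Proposition \ref{tails} gives $\|\sigma^*\|_{C^j}\le C_jr^{-\Gamma-1}$. We apply Lemma \ref{remez}, with $c=1/4$, to $\sigma^*-Q_r$ on the ball of radius $r^{1/2}$ in the parameter of the plaque. This proves the estimate. For the last claim we take $*=u$ and use Lemma \ref{compare}(a).
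\end{proof}

\subsection{Existence of a regular point}

\begin{proposition}\label{one point}
Under assumption {\em (B)} there is a regular point.
\end{proposition}

\begin{proof}
By Pesin theory \cite{BP}, almost every $z$ has smooth local stable and unstable disks $S(z)$ and $U(z)$ which depend measurably on $z$ and form absolutely continuous families. By (B) they have complementary dimensions and are transverse at $z$. For some $\gamma>0$ they satisfy $\|D^j(f^n|_{S(z)})\|\le C_j(z)e^{-\gamma n}$, and likewise for $f^{-n}$ on $U(z)$. The bounds for $j\ge2$ follow from those for $j=1$ by the chain rule, since the $C^j$ size of the local manifolds is tempered along the orbit. By Lemma \ref{hol}, each disk carries a smooth function that agrees with $\sigma$ at the points of $Y$.

We choose a compact set $\Lambda\subset Y$ of positive measure on which the disks have uniform size, and on which the disks and these functions depend continuously on $z$ in the $C^\infty$ topology. We may assume that $\Lambda$ is the support of $\mu|_\Lambda$, and that it is so small that $S(z)\cap U(z')$ is a single point $[z,z']$ for all $z,z'\in\Lambda$. By absolute continuity, $[z,z']\in Y$ for almost every pair. So the functions on $S(z)$ and $U(z')$ agree at $[z,z']$ for almost every pair, and then for every pair by continuity. We denote all these functions by $\sigma$.

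Let $x\in\Lambda$ be a density point. We use smooth coordinates centered at $x$ in which $T_xS(x)$ and $T_xU(x)$ are coordinate planes. Let $B_r$ be the product of the balls of radius $r$ in these planes. Let $\Sigma_r$ be the collection of the parts in $B_{2r}$ of the disks $S(z)$ and $U(z)$ with $z\in\Lambda\cap B_r$. We fix $D\in\N$.

\smallskip
{\it Claim.} For every $\e>0$ there is $\delta>0$ such that the following holds for $r<\delta$. Let $g$ be a collection of functions on the disks of $\Sigma_r$ that agree at the points $[z,z']$. Suppose that $|g|\le1$ and that the derivatives of order $D+1$ along the disks are at most $\delta r^{-D-1}$. Then there is a polynomial $p$ of degree at most $2D$ such that $|p|\le1$ on $B_r$ and $|g-p|\le\e$ on $\Sigma_r\cap B_r$.

\smallskip
Indeed, take a sequence of counterexamples with $\delta\to0$ and dilate by $1/r$. The disks become parallel to the coordinate planes. Both families become dense in $B_1$, since $x$ is a density point. On each disk, $g$ is uniformly Lipschitz and within $o(1)$ of a polynomial of degree at most $D$. Any two points $y,y'$ on the disks in $B_1$ are joined along at most three disks by a path of length at most $C|y-y'|+o(1)$. So a subsequence converges uniformly to a function on $B_1$ that is a polynomial of degree at most $D$ in each group of variables separately. This function is a polynomial of degree at most $2D$, a contradiction.

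In the situation of the claim, let $p'$ be the part of $p$ of degree at most $D$. We fix small $\theta$, and then small $\e$, so that
$$
|g-p'|\le\e+C\theta^{D+1}\le\theta^{D+1/2}\quad\text{on }\Sigma_{\theta r}.
$$
Let $M_0$ bound the $C^{D+1}$ norms of $\sigma$ on the disks. For small $r_*$ we set $s_k=\theta^kr_*$ and $M=M_0r_*^{-D-1/2}$. Starting with $Q_0=0$, we construct polynomials $Q_k$ of degree at most $D$, with coefficients at most $M$, such that
$$
|\sigma-Q_k|\le Ms_k^{D+1/2}\quad\text{on }\Sigma_{s_k}.
$$
Given $Q_k$, the derivatives of order $D+1$ of $g=(\sigma-Q_k)/(Ms_k^{D+1/2})$ are at most $Cs_k^{1/2}s_k^{-D-1}$. So the claim applies, and we set $Q_{k+1}=Q_k+Ms_k^{D+1/2}p'$. A coefficient of degree $i$ changes by at most $CMs_k^{D+1/2-i}$. Hence the coefficients stay below $M$ if $r_*$ is small. They converge to those of a polynomial $Q$ with $|\sigma(z)-Q(z)|=O(|z|^{D+1/2})$ for $z\in\Lambda$. Since $D$ is arbitrary and $x$ is a density point, Lemma \ref{criterion} shows that $x$ is regular.
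\end{proof}

\subsection{Propagation of regularity along the leaves}

\begin{proposition}\label{propagation}
If $x$ is regular and $y$ is joined to $x$ by a short leg, then $y$ is regular. If $x$ ranges over a uniformly regular set, then the set of such $y$ is uniformly regular.
\end{proposition}

\begin{proof}
It suffices to consider a stable leg, since we may replace $f$ by $f^{-1}$. All estimates below are uniform in $x$ and $y$.

Let $P=P_x$ and fix $K$. For small $\rho$, let $N$ and $w_k$ be as in Section \ref{boxes}, and set
$$
n=\lfloor\e|\log\rho|\rfloor\quad\text{and}\quad r=\rho^\beta.
$$
We take $\e>0$ so small that $n<N$ and each of the finitely many factors $e^{Cn}$ below is at most $\rho^{-a/2}$. The exponent $\beta\ge2$ will be fixed in Step 5. Neither $\e$ nor $\beta$ depends on $K$. Two large integers $K_1$ and $D$, depending on $K$, will be fixed in Step 4. The constants $C_j$ may depend on them. Our goal is to construct an admissible family $Q_r$ at $y$ such that $\{|\sigma-Q_r|>r^K\}$ is box-thin at $y$.

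We define $P'$ on $B(x_n,e^{-Cn})$ by $P'(f^nz)=\A^n_zP(z)$. By \eqref{crude},
\begin{equation}\label{P'}
\|P'\|_{C^j}\le C_j\,e^{Cn(j+1)}.
\end{equation}

\smallskip
\noindent{\bf Step 1. Good plaques.}
Let $\tau\in\{\rho,r\}$. We call a stable plaque $W$ at $x$ {\em $\tau$-good} if
\begin{itemize}
\item[(i)] $|\sigma^s-P|\le\tau^{K_1}$ on $W\cap B(x,\tau^{1/2})$, and
\item[(ii)] $W$ contains a point $z\in Y\cap B(x,\tau^{1/2})$ with $T(f^nz)\le\tau^{-\Gamma}$.
\end{itemize}
The unions of the remaining plaques form a family indexed by $\tau$ that is box-thin at $x$. For (i), we apply Lemma \ref{spread} to $P$ twice: first to pass from thin to box-thin, and then with $*=s$. For (ii), we use invariance of $\mu$ and the choice of $\Gamma$.

For a plaque $W$ that meets $J(x,\tau,t)$, let $s\mapsto z_W(s)$, $|s|\le r_1$, be the stable plaque at $x_n$ containing $f^nW$. If $W$ is $\tau$-good, then Proposition \ref{tails} at the point $f^nz$ from (ii) gives
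\begin{equation}\label{smooth on plaque}
\|\sigma^s\circ z_W\|_{C^j}\le C_j\,\tau^{-\Gamma-1}.
\end{equation}
For $|s|\le r$, the point $f^{-n}z_W(s)$ lies on $W$ within distance $O(\tau e^{Cn})$ of $x$. So (i) and invariance of $\sigma^s$ give
\begin{equation}\label{close to P'}
|(\sigma^s-P')(z_W(s))|\le e^{Cn}\tau^{K_1}\quad\text{for }|s|\le r.
\end{equation}

\smallskip
\noindent{\bf Step 2. Transverse coordinates.}
Let $\Theta=Df^n|_{E^c_x}$. For a point $z$ in the chart at $x_n$ whose orbit stays in the charts up to time $N$, we define
$$
\zeta(z)=\big(\rho^{-1}\Theta^{-1}z^c,\ w_N^{-1}(f^{N-n}z)^u\big)\in\R^{d_c+d_u}.
$$
Let $W$ be a stable plaque through a point $z\in J(x,\rho,4)$, and let $\zeta_W=\zeta\circ z_W$. We have
$$
\frac{\la_{N-n}(x_n)}{\xi_{N-n}(x_n)}\le\rho^{1+a}\,\frac{\xi_n}{\la_n}\le\rho^{1+a}e^{Cn}\le w_n.
$$
So Lemma \ref{stable} applies to $f^nz$, with $(x_n,w_n,N-n)$ in place of $(x,\rho,N)$. It shows that $|z_W(s)^c|\le Cw_n$ for $|s|\le r_1$. Since $r\le w_n$, it also shows that
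\begin{equation}\label{in the box}
|f^{k-n}z_W(s)|\le Cw_k\quad\text{for }|s|\le r\text{ and }n\le k\le N.
\end{equation}
By \eqref{weights}, the oscillation of $(f^{N-n}z_W(s))^u$ over $|s|\le r_1$ is at most $C\la_N/\la_n\le C\rho^{a/2}w_N$. Both this function and $z_W(s)^c$ have bounded derivatives of all orders, by \eqref{leaf}. We set
$$
\eta=\e|\log\vartheta|/2\quad\text{and}\quad L=\rho^{-\eta}/(\xi_n\hat\xi_n).
$$
We apply \eqref{interpolation} to the two functions, using that $w_n,w_N\ge\rho^C$ and $\|\Theta^{-1}\|\le1/\xi_n$. This gives the first inequality below, and center bunching gives the second:
\begin{equation}\label{slow}
\|D^j\zeta_W\|\le C_jL\ \text{ for }j\ge1,\qquad\la_nL\le\vartheta^n\rho^{-\eta}\le C\rho^\eta.
\end{equation}
Let $I=\{|s|\le\la_n\}$. As $Df^n_x$ is block diagonal, $(f^nz)^c=\Theta z^c+O(\rho^2e^{Cn})$. Also, $(f^nz)^s\in I$. Hence by \eqref{slow},
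\begin{equation}\label{constant}
\zeta_W(s)=(z^c/\rho,\,q(z))+o(1)\quad\text{uniformly for }s\in I.
\end{equation}

\smallskip
\noindent{\bf Step 3. Interpolation.}
We fix points $\zeta_1,\dots,\zeta_l$ in the unit ball of $\R^{d_c+d_u}$ at which interpolation by polynomials of degree at most $D$ has a unique solution. This property is stable under small perturbations of the points. By Step 1, Lemma \ref{compare}(c) and \eqref{constant}, for small $\rho$ there are $\rho$-good plaques $W_1,\dots,W_l$ meeting $J(x,\rho,4)$ such that $\zeta_{W_i}(s)$ is within such a perturbation of $\zeta_i$ for all $s\in I$. For $s\in I$, let $p_s$ be the polynomial of degree at most $D$ with
$$
p_s(\zeta_{W_i}(s))=\sigma^s(z_{W_i}(s)),\qquad i=1,\dots,l.
$$
By \eqref{smooth on plaque} and \eqref{slow}, the derivatives of order $j$ in $s$ of its coefficients are at most $C_j\rho^{-\Gamma-1}L^j$.

Now fix $t$, and let $W$ be any $r$-good plaque that meets $J(x,r,t)$. For small $\rho$, this box is contained in $J(x,\rho,4)$. We consider
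$$
E(s)=\sigma^s(z_W(s))-p_s(\zeta_W(s))=\sigma^s(z_W(s))-\sum_i\ell_i(s)\,\sigma^s(z_{W_i}(s)).
$$
Here the $\ell_i(s)$ are the Lagrange weights, and they are bounded by a constant depending on $D$. The estimates above give
\begin{equation}\label{E}
\|D^jE\|\le C_j\,r^{-\Gamma-1}L^j\le C_j\,\rho^{-\beta(\Gamma+1)}(\rho^\eta/\la_n)^j\quad\text{on }I.
\end{equation}

\smallskip
\noindent{\bf Step 4. The interpolation error is small.}
First let $|s|\le r$. By \eqref{close to P'}, replacing $\sigma^s$ by $P'$ in the last formula for $E(s)$ changes it by $O(\rho^{K_1-1})$. By \eqref{in the box}, the points $z_W(s)$ and $z_{W_i}(s)$ lie in the chart $\Psi$ of Lemma \ref{chart}. At each of them, $P'=g_s\circ\zeta$, where
$$
g_s(\zeta^c,\zeta^u)=P'\big(\omega_n\Psi(\omega_n^{-1}(s,\,\rho\,\Theta\zeta^c),\ \rho^a\zeta^u)\big).
$$
We have $\omega_ne^{Cn}\le1$ and $\|\rho\,\Theta\|/\omega_n\le\rho^a$. So \eqref{P'} and Lemma \ref{chart} give $\|D^jg_s\|\le C_je^{Cn}\rho^{aj}$ on the ball $|\zeta|\le5$. Thus $g_s$ is within $O(\rho^{aD})$ of a polynomial of degree at most $D$. Interpolation reproduces such polynomials exactly, and hence
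$$
|E(s)|=O(\rho^{K_1-1}+\rho^{aD})\quad\text{for }|s|\le r.
$$
The set $\{|s|\le r\}$ has measure at least $\rho^{\beta d}$. We apply Lemma \ref{remez} to $E$ on $I$, with $\rho$ as the small parameter. The exponents in \eqref{E} do not depend on $K_1$ or $D$. So we can choose $K_1$ and $D$ large enough that, for all small $\rho$,
\begin{equation}\label{E small}
|E(s)|\le\rho\,r^K\quad\text{for all }s\in I.
\end{equation}

\smallskip
\noindent{\bf Step 5. The approximation near $y$.}
We define $Q'(z)=p_{z^s}(\zeta(z))$ near $y_n$, and
$$
Q_r(z)=(\A^n_z)^{-1}Q'(f^nz)\quad\text{near }y.
$$
Since $r_2$ is small, $|y_n^s|\le\la_n/2$, and we have $\zeta(y_n)=0$. Recall that $N\le C|\log\rho|$. By \eqref{crude} and \eqref{weights}, $\zeta$ is defined and bounded by $1$ on a ball of radius $\rho^C$ around $y_n$, where it satisfies $\|D^j\zeta\|\le C_j\rho^{-Cj}$. Together with the bounds for $p_s$, this gives an exponent $\beta_0\ge1$, independent of $K$, $K_1$, $D$ and $\beta$, such that
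$$
\|Q_r\|_{C^j(B(y,\rho^{\beta_0}))}\le C_j\,\rho^{-\beta_0(j+1)}\quad\text{for all }j.
$$
We take $\beta=4\beta_0$. Then $Q_r$ is admissible at $y$.

Let $z\in J(y,r,t)$ lie on an $r$-good plaque $W$. By Lemma \ref{compare}(b), $W$ meets $J(x,r,t')$. Also, $f^nz=z_W(s)$ for some $s\in I$. So \eqref{E small} gives
$$
|\sigma^s(z)-Q_r(z)|\le e^{Cn}|E(s)|\le r^K.
$$
By Step 1 and Lemma \ref{compare}(b), the union of the plaques that are not $r$-good is box-thin at $y$. Since $\sigma^s=\sigma$ almost everywhere, $\{|\sigma-Q_r|>r^K\}$ is box-thin at $y$. As $K$ was arbitrary, Lemmas \ref{spread} and \ref{criterion} show that $y$ is regular.
\end{proof}

\subsection{Completion of the proof}
Every point of $X$ is joined to the regular point of Proposition \ref{one point} by a bounded number of short legs. By Proposition \ref{propagation}, $X$ is uniformly regular.

Let $x'\in B(x,r)$, with $r$ small. For any $K'$, both $P_x$ and $P_{x'}$ are within $r^{K'}$ of $\sigma$ on most of $B(x,r)$. By Lemma \ref{remez}, for every $K$ we have
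$$
\|P_x-P_{x'}\|_{C^K(B(x,r))}\le r^K
$$
for all small $r$, uniformly in $x$ and $x'$. Thus the jets of $P_x$ at $x$ satisfy Whitney's compatibility conditions of all orders, and so $\tilde\sigma(x)=P_x(x)$ is smooth. Finally, $\sigma(x)=P_x(x)$ at every point of approximate continuity of $\sigma$, and hence almost everywhere. \qed

\section{Proofs of Theorems \ref{isometric} and \ref{conjugacy} and Corollary \ref{projective}}\label{other proofs}

\subsection{Proof of Theorem \ref{isometric}}
{\bf (a)} Let $\tau$ be a measurable invariant family of inner products. It is an invariant section of the smooth cocycle induced by $\A$ on symmetric bilinear forms. This cocycle preserves the operator norm defined by $\tau$. By Theorem \ref{sections}, $\tau$ coincides almost everywhere with a smooth family of forms. The same applies to the dual inner products. The two smooth families of matrices are inverse to each other by continuity, so they are positive definite everywhere.

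A conformal structure is represented by an inner product of determinant one, and this inner product is invariant under $|\det\A_x|^{-1/m}\A_x$. So the second claim follows from the first.

\smallskip
\noindent{\bf (b)} By (a), it suffices to find a measurable invariant family of inner products. Its existence is known \cite{Sch}, and we recall an argument. The space $\mathcal P$ of inner products on $\R^m$ is a symmetric space of non-positive curvature, on which $GL(m,\R)$ acts by isometries. Let $\hat f(x,\tau)=(fx,(\A_x)_*\tau)$ and fix $\tau_0\in\mathcal P$. Since $\A$ is bounded in measure, the measures $\hat f^n_*(\mu\times\delta_{\tau_0})$ are tight. A limit of their averages is an invariant probability measure projecting to $\mu$. Its conditional measures satisfy $\nu_{fx}=(\A_x)_*\nu_x$ almost everywhere.

Let $R_x$ be the least positive integer such that some closed ball of radius $R_x$ has $\nu_x$-measure at least $2/3$. Any two such balls intersect, so the set of their centers is bounded. The circumcenter $\tau_x$ of this set is measurable in $x$ and invariant. \qed

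\subsection{Proof of Theorem \ref{conjugacy}}
The cocycle $|\det\B_x|^{-1/m}\B_x$ is smooth and bounded, so by Theorem \ref{isometric}(b) it preserves a family of inner products. Let $\|\cdot\|_x$ be the corresponding operator norm on $m\times m$ matrices. Then $\|\B_xv\B_x^{-1}\|_{fx}=\|v\|_x$.

The conjugacy $\Phi$ is an invariant section of the smooth linear cocycle $v\mapsto\A_xv\B_x^{-1}$. This cocycle preserves the measurable norm $v\mapsto\|\Phi_x^{-1}v\|_x$, because
$$
\Phi_{fx}^{-1}\A_x\,v\,\B_x^{-1}=\B_x(\Phi_x^{-1}v)\B_x^{-1}.
$$
Similarly, $\Phi^{-1}$ is an invariant section of $v\mapsto\B_xv\A_x^{-1}$, which preserves the norm $v\mapsto\|v\Phi_x\|_x$. By Theorem \ref{sections}, $\Phi$ and $\Phi^{-1}$ coincide almost everywhere with smooth matrix functions. By continuity, these functions are inverse to each other, and the conjugacy equation holds everywhere. \qed

\subsection{Proof of Corollary \ref{projective}}
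Let $\A^n_x=\Phi_{f^nx}\circ\B^n_x\circ\Phi_x^{-1}$, where all $\B^n_x$ lie in a compact set $\mathcal K\subset\mathrm{Homeo}(\mathcal M)$. Given $\e>0$, there is a compact set $\mathcal K'$ that contains $\Phi_x$ for $x$ in a set of measure at least $1-\e$. Then for each $n$, the map $\A^n_x$ lies in the compact set $\mathcal K'\mathcal K(\mathcal K')^{-1}$ for $x$ in a set of measure at least $1-2\e$.

The map from $SL(m,\R)$ to $\mathrm{Homeo}(\mathcal M)$ is proper. Indeed, an unbounded sequence of matrices has a subsequence which, after normalization, converges to a nonzero singular matrix. The corresponding projective maps cannot converge to a homeomorphism. Hence $\A$ is bounded in measure. The inner products given by Theorem \ref{isometric}(b) induce the required metrics on $\mathcal M$. \qed

\end{document}
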